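\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb,enumerate}
\usepackage{hyperref}

\renewcommand{\L}{\mathcal{L}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

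\title[Components of the variety of nilpotent Lie algebras]
{Universality of the irreducible components \\ of the variety of nilpotent Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B30; Secondary 17B56, 14B07, 14E08}
\keywords{Nilpotent Lie algebras, irreducible components, deformations, degenerations, Mn\"ev universality.}

\begin{abstract}
We determine, up to stable birational equivalence, which varieties occur as irreducible components of the
varieties of complex nilpotent Lie algebras: they are all the irreducible varieties defined over $\overline{\Q}$.
Each of them is realized, in every large dimension, by a component whose general member is 3-step nilpotent
and which is also a component of the variety of all Lie algebras.
The construction works over $\Z$. It shows that every singularity of finite type over $\Z$ occurs, up to smooth factors,
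at a Lie algebra all of whose deformations are nilpotent.
\end{abstract}

\maketitle

\section{Introduction}

Let $\L_n$ be the scheme of Lie brackets in dimension $n$, and let $\N_n(\C)\subseteq\L_n(\C)$ be the variety of
complex nilpotent brackets. Since the work of Vergne \cite{V}, a central problem about these varieties has been
to describe their irreducible components.
The components of $\L_n(\C)$ are known for $n\le 7$ \cite{CD,KN}.
The variety $\N_n(\C)$ is irreducible for $n\le 6$ \cite{GO1,Se}, and lists of its components
for $n=7,8$ are given in \cite{AG,AGGV}.
Herrera-Granada and Tirao \cite{HT1} single out the general problem for $\N_n(\C)$ as one that no available method reaches.

A second problem is how $\N_n(\C)$ sits inside $\L_n(\C)$.
Vergne's conjecture says that no nilpotent orbit is open in $\L_n(\C)$.
The conjecture of Grunewald and O'Halloran \cite{GO2} says that every nilpotent bracket lies in the closure of a different orbit.
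In the form recalled in \cite{IKV}, where that orbit is required to be non nilpotent,
it implies that no component of $\N_n(\C)$ is a component of $\L_n(\C)$.

The evidence for these conjectures comes from semisimple derivations.
If a nilpotent Lie algebra has a codimension 1 ideal with a nonzero semisimple derivation,
then it has non nilpotent deformations \cite{C,GO2}.
Herrera-Granada and Tirao turned such deformations into degenerations for algebras of rank $\ge 1$
and in dimension $\le 7$ \cite{HT1}, and for filiform algebras of dimension 8 \cite{HT2}.
A filiform algebra of dimension 13 with no ideal of this kind is studied in \cite{HTV}.

In this paper we solve the first problem up to stable birational equivalence, with components that also bear on the second.
Since $\N_n(\C)$ is defined over $\Q$, its components are defined over $\overline{\Q}$.
We prove that there is no other restriction.

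\begin{thm}\label{thm:1}
Let $X$ be an irreducible complex variety defined over $\overline{\Q}$. For every sufficiently large $n$,
the variety $\N_n(\C)$ has an irreducible component that is birational to $X\times\C^N$ for some $N$.
Its general member is 3-step nilpotent, and it is also an irreducible component of $\L_n(\C)$.
\end{thm}

Thus a birational classification of the components would contain the stable birational classification of all varieties over number fields.
The number of steps is optimal. The brackets that take values in a central subspace of given dimension
are parametrized by a vector bundle over a Grassmannian, so components of 2-step algebras are unirational.

Theorem \ref{thm:1} follows from a statement over $\Z$ that keeps track of the scheme structure.
An \emph{incidence scheme} parametrizes configurations of points and lines in the projective plane with prescribed incidences;
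see \S\ref{sec:incidence}.

\begin{thm}\label{thm:2}
Let $\I$ be an incidence scheme. For every sufficiently large $n$ there are an integer $N$,
an open subscheme $U\subseteq\I\times\A^N$ that maps onto $\I$, and an open immersion $U\to\L_n$,
such that the Lie algebra over $U$ is 3-step nilpotent.
Isomorphic Lie algebras in $U$ lie over the same point of $\I$.
\end{thm}

\begin{cor}\label{cor:3}
\begin{enumerate}[\rm (i)]
\item Let $y$ be a point of a scheme $T$ of finite type over $\Z$. For every sufficiently large $n$,
some open subscheme of $\L_n$ consisting of 3-step nilpotent Lie algebras has a smooth morphism to $T$ whose image contains $y$.
\item In every sufficiently large dimension there is a complex nilpotent Lie algebra which is a degeneration
only of Lie algebras isomorphic to it.
\end{enumerate}
\end{cor}

Part (i) is Murphy's law, in the sense of Vakil \cite{Va}, for the nilpotent components of $\L_n$.
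Part (ii) says that the Grunewald-O'Halloran conjecture fails in these components.
Our algebras have many moduli, so they do not decide Vergne's conjecture,
and we do not determine the least dimension in which any of these phenomena appears.

The universality of configurations is due to Mn\"ev \cite{M} and Sturmfels \cite{St}, and we use its version for schemes by Lee and Vakil \cite{LV}.
The closest earlier results concern commutative algebras: the non smoothable components of Iarrobino and Emsalem \cite{IE},
Erman's Murphy's law for Hilbert function strata \cite{E}, and Jelisiejew's Murphy's law up to retraction for Hilbert schemes of points \cite{J}.
From the last of these we take the plan of surrounding a given structure by a frame that rules out deformations of negative degree.

Our frame is a 3-step version of the Lie algebra of a graph \cite{DM}, with a configuration placed at one vertex.
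This algebra is graded, so it has non nilpotent deformations by \cite{C,GO2}.
We remove them by a linear deformation which writes every central basis vector, in many disjoint ways, as a bracket of two generators.
The main point, Proposition \ref{prop:main}, is that the resulting algebra has only the evident deformations.

In this paper brackets are alternating and rings are commutative. Modules defined over $\Z$ keep their names after extension of scalars.

\section{Lie algebras from configurations}

The scheme $\L_n$ is defined, in the affine space over $\Z$ of alternating bilinear maps $\mu$, by the vanishing of
\[ J(\mu)(x,y,u)=\cyc\mu(\mu(x,y),u). \]
The group $GL_n$ acts on it by $(g\cdot\mu)(x,y)=g\mu(g^{-1}x,g^{-1}y)$.

\subsection{Incidence schemes}\label{sec:incidence}

Take finitely many labels for points and for lines, and decide for each point and each line whether or not they are to be incident.
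The \emph{incidence scheme} $\I$ of these data parametrizes the configurations of distinct points and distinct lines in $\mathbb P^2_\Z$
that have exactly these incidences, and whose first four points are $(0:0:1)$, $(0:1:0)$, $(1:0:0)$, $(1:1:1)$.
This includes the incidence schemes of \cite{LV}.
If the first four points are allowed to be any projective frame, we get a scheme $\R\simeq PGL_3\times\I$.

We view the points and lines as subbundles $K_1,\dots,K_s$, of rank 1 or 2, of a free module $V_o$ of rank 3, with $K_1,\dots,K_4$ the frame.
The remaining conditions that define $\R$ say precisely that, for $i\ne j$, the module $V_o/(K_i+K_j)$ is locally free of a prescribed rank.
This rank is 1 for two points and for a point on a line. It is 0 for two lines and for a point off a line.

The next lemma is the classical construction of von Staudt (see \cite{St}).

\begin{lemma}\label{lem:staudt}
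Let $X$ be an integral scheme of finite type over $\Q$. There is an incidence scheme $\I$
such that $X$ and $\I_\Q$ have isomorphic nonempty open subschemes.
\end{lemma}

\begin{proof}
We may assume that $X\subseteq\A^m_\Q$ is given by equations $f_j=g_j$ with nonnegative integer coefficients.
Let $x_1,\dots,x_m$ be the coordinates in the function field $F$ of $X$.
In $\mathbb P^2(F)$ the frame consists of the affine points $(0,0)$, $(1,1)$ and the horizontal and vertical directions.
Joins and intersections produce from it the axes, the diagonal, the line at infinity, the points $(1,0)$, $(0,1)$ and the direction of slope $-1$.
Add the points $(x_i,0)$.

From $(a,0)$ and $(b,0)$ we obtain $(a,b)$ using horizontal and vertical lines and the diagonal.
The line of slope $-1$ through $(a,b)$ gives $(a+b,0)$.
The line through $(0,0)$ and $(1,b)$ gives $(a,ab)$, and hence $(ab,0)$.
Each step joins two distinct points or intersects two distinct lines.
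Continue until the points $(f_j(x),0)=(g_j(x),0)$ have been constructed from both expressions.
Label each point and line used once, and let $\I$ be defined by their incidences over $F$.

In a realization over a $\Q$-algebra, the points labelled $(x_i,0)$ have coordinates $(\xi_i,0)$.
They determine everything else, and $f_j(\xi)=g_j(\xi)$. So we have a monomorphism $\I_\Q\to X$.
The configuration over $F$ spreads out to a section over a nonempty open subset of $X$, over which the monomorphism is then an isomorphism.
\end{proof}

\subsection{The graph}

From now on $\I$ is fixed, and $\Delta=\max(19,s+8)$.

\begin{lemma}\label{lem:graph}
For every sufficiently large $M$ there is a bipartite graph $\Gamma$, with sides $\Omega_1\sqcup\{o\}$ and $\Omega_2$
where $|\Omega_1|=|\Omega_2|=M$, such that:
\begin{enumerate}[\rm (i)]
\item $\Gamma$ has no 4-cycles;
\item $o$ has $s+8$ neighbors, every other vertex has at least 8 neighbors different from $o$, and all degrees are at most $\Delta$;
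\item the only automorphism of $\Gamma$ that fixes $o$ is the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega_1=\{u_t\}$ and $\Omega_2=\{v_t\}$, with $t\in\Z/M$. Join $u_t$ to $v_{t+2^j-3}$ for $0\le j\le 7$.
The nonzero differences of powers of 2 are distinct, so for large $M$ this 8-regular graph has no 4-cycles.

List $u_1,\dots,u_5,v_1,\dots,v_5$ as $m_1,\dots,m_{10}$.
Join $m_j$ to $j+1$ further vertices on the opposite side, and join $o$ to $s+8$ vertices of $\Omega_2$.
Choose all these new endpoints at distance at least 4, in the 8-regular graph, from one another and from the $m_j$.
Then (ii) holds. A 4-cycle through a new edge would leave its new endpoint along three old edges and arrive at some $m_j$.
This is impossible, so (i) holds.

An automorphism fixing $o$ fixes $m_j$, the only other vertex of degree $9+j$.
By (i), if it fixes two neighbors of a vertex then it fixes that vertex.
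Since $u_t$ is adjacent to $v_{t-1},v_{t-2}$ and $v_t$ is adjacent to $u_{t-1},u_{t-5}$, induction on $t$ gives (iii).
\end{proof}

Vertices other than $o$ are called \emph{ordinary}. Two vertices are \emph{separated} if they are distinct and not adjacent.
We write $N(a)$ for the set of neighbors of $a$, and $N[S]$ for a set $S$ together with all neighbors of its vertices.

Choose $s$ neighbors $c_1,\dots,c_s$ of $o$.
A neighbor $c$ of a vertex $b$ is \emph{good} if $c$ is ordinary and the edge $bc$ is none of the edges $oc_i$.
Every vertex has at least 8 good neighbors. If $a\ne b$, then $N[a]$ contains at most one neighbor of $b$, because $\Gamma$ is bipartite without 4-cycles.
Hence
\begin{equation}\label{eqn:good}
\text{if $|S|\le 7$ and $b\notin S$, then $b$ has a good neighbor outside $N[S]$.}
\end{equation}

\subsection{Construction of the brackets}

Let $V_a=\Z e_a$ for ordinary $a$, let $V_o=\Z^3$, and let $V=\bigoplus_a V_a$.
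A \emph{multidegree} is a formal sum of vertices, and $V_a$ has multidegree $a$.

Take a point $(K_i)$ of $\R$ with values in a ring. Put $\cW_{o+c_i}=(V_o/K_i)\otimes V_{c_i}$,
put $\cW_{a+b}=V_a\otimes V_b$ for the other edges $ab$, and put $\cW_{a+b}=0$ if $ab$ is not an edge.
The direct sum $\cW$ of these modules is a quotient of $\Lambda^2V$; write $[x,y]_0$ for the image of $x\wedge y$.
Let $\cZ$ be the quotient of $\cW\otimes V$ by the elements $\cyc[x,y]_0\otimes u$.
Then $V\oplus\cW\oplus\cZ$ is a multigraded 3-step nilpotent Lie algebra.

We have $\cZ_\tau=0$ unless $\tau=a+b+c$ with $a,c\in N(b)$, where $a=c$ is allowed. Such a $\tau$ is called a \emph{path}.
For $a\ne c$, the module $\cZ_\tau$ is the pushout of the two quotients $\cW_{a+b}\otimes V_c$ and $V_a\otimes\cW_{b+c}$ of $V_a\otimes V_b\otimes V_c$.
For $a=c$ ordinary it is $\cW_{a+b}\otimes V_c$.
So if $c$ is a good neighbor of $b$ and $a\in N(b)$, then $\ad e_c$ gives isomorphisms
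\begin{equation}\label{eqn:iso}
 V_b\xrightarrow{\ \sim\ }\cW_{b+c},\qquad \cW_{a+b}\xrightarrow{\ \sim\ }\cZ_{a+b+c}.
\end{equation}
The only paths not covered by \eqref{eqn:iso} give
\[ \cZ_{2o+b}\simeq S^2\cW_{o+b},\qquad \cZ_{c_i+o+c_j}\simeq V_o/(K_i+K_j). \]
Thus all these modules are locally free, of ranks that do not depend on the point of $\R$.

Fix free $\Z$-modules $W_\eta$ and $Z_\tau$ of the same ranks as $\cW_\eta$ and $\cZ_\tau$.
We reserve the letters $\eta$ and $\tau$ for multidegrees with two and three terms.
The ranks of $V$ and of these modules add up to at most $CM$, where $C$ depends only on $s$.
Given a large $n$, take $M=\lfloor(n-1)/C\rfloor$ and add a nonzero free module $Z_0$ so that
\[ \n=V\oplus W\oplus Z,\qquad W=\bigoplus_\eta W_\eta,\qquad Z=Z_0\oplus\bigoplus_\tau Z_\tau, \]
has rank $n$. Fix a basis of $Z$ adapted to this decomposition.
For a set $S$ of vertices, let $I_S$ be the sum of those $V_a$, $W_\eta$, $Z_\tau$ whose multidegree involves a vertex of $S$.
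Note that $Z_0$ is never one of the summands of $I_S$.

Let $P$ be the linear space of alternating bilinear maps $\mu$ on $\n$ such that
\[ \mu(V_a,V_b)\subseteq W_{a+b}\oplus Z,\qquad \mu(W_\eta,V_a)\subseteq Z_{\eta+a},\qquad \mu(W,W)=\mu(Z,\n)=0. \]
Write $\mu=\mu_0+\psi$, where $\psi:\Lambda^2V\to Z$ and $\mu_0$ preserves multidegrees. We also write $[\,,]$ for $\mu$ and $[\,,]_0$ for $\mu_0$.
The map $J(\mu)$ does not depend on $\psi$.

Let $Y$ be the open subscheme of $P\cap\L_n$ defined by three conditions:
the maps $V_a\otimes V_b\to W_{a+b}$ are onto;
the kernels $K_i$ of the maps $V_o\to W_{o+c_i}$ are such that $K_1,\dots,K_4$ is a frame;
and the induced maps $\cZ_\tau\to Z_\tau$ are isomorphisms.
By \S\ref{sec:incidence}, a point of $Y$ is the same as
\begin{equation}\label{eqn:points}
\text{a point of $\R$,\quad isomorphisms $\cW_\eta\simeq W_\eta$ and $\cZ_\tau\simeq Z_\tau$,\quad and an arbitrary $\psi$.}
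\end{equation}
In particular there is a morphism $Y\to\R\to\I$, and all algebras in $Y$ are 3-step nilpotent.

\begin{lemma}\label{lem:detect}
Let $\mu$ be a point of $Y$ with values in a ring, let $|S|\le 7$, and let $\xi\in V\oplus W$.
\begin{enumerate}[\rm (a)]
\item If $[\xi,e_c]_0\in I_S$ for all ordinary $c\notin N[S]$, then $\xi\in I_S$.
\item If $[\xi,e_c]_0=0$ for all those $c$, then the multidegrees of the nonzero components of $\xi$ involve only vertices of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be a multidegree involving a vertex $b\notin S$, and let $c\notin N[S]$ be a good neighbor of $b$.
The component of $[\xi,e_c]_0$ of multidegree $\gamma+c$ is $[\xi_\gamma,e_c]_0$.
By \eqref{eqn:iso} it vanishes only if $\xi_\gamma=0$.
This proves (b). It also proves (a), since $\gamma+c$ avoids $S$ when $\gamma$ does.
\end{proof}

\subsection{Isomorphisms}

Let $H\subseteq GL_n$ be the group of invertible maps $g$ such that
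\[ gV_a\subseteq V_a\oplus W\oplus Z,\qquad gW_\eta\subseteq W_\eta\oplus Z,\qquad gZ_0\subseteq Z,\qquad gZ_\tau\subseteq Z_\tau. \]
It preserves $P$, $Y$ and the fibers of $Y\to\I$.

\begin{proposition}\label{prop:isom}
Let $A$ be a local ring and let $\mu,\mu'\in Y(A)$. If $g\in GL_n(A)$ and $g\cdot\mu=\mu'$, then $g\in H(A)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:detect} with $S=\emptyset$, the center of both algebras is $Z$ and their second center is $W\oplus Z$.
So $g$ induces an automorphism $\bar g$ of $V$, which carries the kernel $R$ of $\mu_0:\Lambda^2V\to W$ to the corresponding kernel for $\mu'$.

Let $\mathfrak t$ be the set of $D\in\End(V)$ whose action on $\Lambda^2V$ as a derivation preserves $R$.
It contains the projections $\pi_a$ onto the $V_a$. Conversely, let $D\in\mathfrak t$ and $x\in V_a$.
For ordinary $c\notin N[a]$ we have $[Dx,e_c]_0=-[x,De_c]_0\in I_a$, so $Dx\in V_a$ by Lemma \ref{lem:detect}.
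It follows that $D$ preserves each $K_i$. As the $K_i$ include a frame, $D$ is a scalar on $V_o$.
Thus $\mathfrak t=\bigoplus_a A\pi_a$, and the same holds for $\mu'$.

Conjugation by $\bar g$ is therefore an automorphism of the ring $\mathfrak t$.
Since $A$ is local, it permutes the idempotents $\pi_a$. The resulting permutation of the vertices preserves ranks and adjacency,
so it is the identity by Lemma \ref{lem:graph}. Hence $gV_a\subseteq V_a\oplus W\oplus Z$.
The other conditions follow by taking brackets.
\end{proof}

\section{Deformations}

In this section $k$ is any field and $\mu=\mu_0+\psi$ is a point of $Y(k)$.
The bracket $\mu_0$ is arbitrary, and $\psi$ is chosen as follows.

\subsection{The linear deformation}\label{sec:psi}

Order the ordinary vertices. Divide each $\Omega_i$ into $\Delta+5$ \emph{cells}, each with at least $\lfloor M/(\Delta+5)\rfloor$ vertices.
For large $n$, each cell contains at least $n$ pairs of vertices.
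In each cell choose, for every basis vector $z$ of $Z$, a different pair $p<q$, and put $\psi(e_p,e_q)=z$.
Fix a basis vector $z_0$ of $Z_0$, and put $\psi(e_p,e_q)=z_0$ whenever $p<q$ lie in different cells of the same $\Omega_i$.
On all other pairs of basis vectors $\psi$ is zero.

If $p,q$ lie in the same $\Omega_i$ and $[e_p,e_q]=z$, we call $p,q$ a \emph{pair for} $z$.
The following properties are clear.
\begin{enumerate}[(P1)]
\item If $a,b$ are separated, then $[V_a,V_b]\subseteq Z$, and $[V_a,V_b]=0$ if they are on opposite sides.
If $a,b$ are adjacent, then $[V_a,V_b]=W_{a+b}$.
\item For $i=1,2$, every basis vector of $Z$ has a pair in $\Omega_i$ that avoids any given set of at most $\Delta+4$ vertices.
\end{enumerate}
In particular a pair can be chosen to avoid both a set $N[a]$ and the vertices of a given path.

\begin{lemma}\label{lem:inner}
Let $S$ have at most one vertex. Let $D:\bigoplus_{b\notin N[S]}V_b\to W$ be a linear map such that
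\[ [Dy,y']+[y,Dy']\in I_S\qquad(y\in V_b,\ y'\in V_{b'}) \]
for all separated $b,b'\notin N[S]$. Then there is $v\in V$ such that $Dy\equiv[v,y]_0$ modulo $I_S$ for all $y$.
\end{lemma}

\begin{proof}
Let $y\in V_b$. Lemma \ref{lem:detect} applied to $S\cup\{b\}$ gives $Dy\equiv\sum_{u\in N(b)}(Dy)_{u+b}$ modulo $I_S$.

For each vertex $u\notin S$ choose a good neighbor $c\notin N[S]$.
By \eqref{eqn:iso} there is $v_u\in V_u$ with $(De_c)_{u+c}=[v_u,e_c]$.
Let $b\notin N[S]$ be another neighbor of $u$, and let $y\in V_b$. Then $b$ and $c$ are separated,
and the hypothesis in multidegree $b+u+c$ gives
\[ 0=[(Dy)_{u+b},e_c]+[y,[v_u,e_c]]=[(Dy)_{u+b}-[v_u,y],e_c]. \]
So $(Dy)_{u+b}=[v_u,y]$ by \eqref{eqn:iso}. Take $v=\sum_u v_u$.
\end{proof}

\subsection{The cocycles}

For an alternating bilinear map $\phi$ on $\n$ and $f\in\End(\n)$, put
\begin{align*}
 \delta\phi(x,y,u)&=\cyc\bigl(\phi([x,y],u)+[\phi(x,y),u]\bigr),\\
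 \partial f(x,y)&=[fx,y]+[x,fy]-f[x,y].
\end{align*}
Thus $\delta$ is the differential of $J$ at $\mu$, and $\delta\partial=0$.
Let $O$ be the space of alternating trilinear maps that vanish when an argument lies in $W\oplus Z$
and send $V_a\times V_b\times V_c$ into $Z_{a+b+c}$. Over any ring, $J$ maps $P$ into $O$.

The next result describes the 2-cocycles of $\mu$. Its hypothesis is weaker than $\delta\phi=0$,
which will allow us to control obstructions as well.

\begin{proposition}\label{prop:main}
If $\delta\phi\in O$, then $\phi\in P+\partial\End(\n)$.
\end{proposition}

\begin{proof}
We change $\phi$ repeatedly by coboundaries $\partial f$, which does not affect the hypothesis.
A map $f$ given on some summands of $\n$ is extended by zero.
Write $\phi^V$ and $\phi^W$ for the components of $\phi$ in $V$ and $W$.
The hypothesis says that $\delta\phi$ always takes values in $Z$, and that it vanishes
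when an argument lies in $W\oplus Z$ and on $V_a\times V_b\times V_c$ when $a+b+c$ is not a path.
We will also use the equation $\delta\phi(x,u,u')=0$ in the form
\begin{equation}\label{eqn:cocycle}
\begin{split}
 \phi(x,[u,u'])={}&[\phi(x,u),u']+[u,\phi(x,u')]+[\phi(u,u'),x]\\
                  &+\phi([x,u],u')+\phi(u,[x,u']).
\end{split}
\end{equation}

\medskip\noindent
\emph{Step 1. We may assume that $\phi(Z,V)\subseteq Z$ and $\phi(Z,W\oplus Z)=0$.}

Let $z$ be a basis vector of $Z$. Since $z$ is central, the equation $\delta\phi(z,\cdot,\cdot)=0$ says that $D=\phi(z,\cdot)$ is a derivation.
Given $x\in V_a$, take a pair $p,q$ for $z$ outside $N[a]$ and on the side opposite to $a$.
Then $x$ commutes with $e_p$ and $e_q$, and \eqref{eqn:cocycle} shows that $\phi(x,z)$ is a sum of brackets.
So $DV\subseteq W\oplus Z$.

If $p,q$ is a pair for a basis vector $z'$, then $Dz'=[De_p,e_q]+[e_p,De_q]\in Z\cap I_{\{p,q\}}$.
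Varying the pair by (P2), we get $DZ=0$.
Hence Lemma \ref{lem:inner}, with $S=\emptyset$, applies to the $W$-component of $D|_V$.
It gives $v_z\in V$ with $\phi^W(z,y)=[v_z,y]_0$ for all $y\in V$.
Subtract $\partial f$, where $f(z)=v_z$. Now each derivation $\phi(z,\cdot)$ maps the generating space $V$ into the center.
So it vanishes on $[\n,\n]=W\oplus Z$.

\medskip\noindent
\emph{Step 2. If $a,b$ are separated, then $\phi^V(V_a,V_b)\subseteq V_a\oplus V_b$.}

Let $x\in V_a$ and $y\in V_b$, and let $c\notin N[\{a,b\}]$ be ordinary.
By (P1) and Step 1, the $W$-component of $\delta\phi(x,y,e_c)$ gives
\begin{equation}\label{eqn:three}
 [\phi^V(x,y),e_c]_0+[\phi^V(y,e_c),x]_0+[\phi^V(e_c,x),y]_0=0.
\end{equation}
The last two terms lie in $I_{\{a,b\}}$, and Lemma \ref{lem:detect} applies.

\medskip\noindent
\emph{Step 3. We have $\phi^V(W,V)=0$.}

Fix an edge $\eta$ and $w\in W_\eta$, and let $E=\phi^V(w,\cdot)\in\End(V)$.
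Write $w$ as a sum of brackets $[y,y']$ of generators at the two ends of $\eta$.
For $x\in V_a$ with $a\notin N[\eta]$, the $V$-component of $\delta\phi(y,y',x)$ and Step 1 show that $Ex=0$.

For arbitrary $x,y\in V$, the $W$-component of $\delta\phi(w,x,y)=0$ reads
\begin{equation}\label{eqn:E}
 \phi^W(w,[x,y])=[Ex,y]_0+[x,Ey]_0.
\end{equation}
The left side vanishes on separated vertices, so $EV_a\subseteq V_a$ for all $a$ by Lemma \ref{lem:detect}.
Then \eqref{eqn:E} gives $\phi^W(W_\eta,W_{\eta'})\subseteq W_{\eta'}$ for every edge $\eta'$.
By skew-symmetry, $\phi^W(W_\eta,W_{\eta'})=0$ if $\eta\ne\eta'$.

Consequently, if $a$ has a good neighbor $c$ with $Ee_c=0$ and $a+c\ne\eta$, then $EV_a=0$, by \eqref{eqn:E} and \eqref{eqn:iso}.
If $a$ is not an end of $\eta$, we can take $c\notin N[\eta]$ by \eqref{eqn:good}.
Once this case is settled, for an end $a$ of $\eta$ we can take any good neighbor $c$ that is not an end of $\eta$. Thus $E=0$.

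\medskip\noindent
\emph{Step 4. If $a,b$ are separated, then $\phi^V(V_a,V_b)=0$. Moreover $\phi(Z,V_a)\subseteq I_a$ for every $a$.}

Fix $x\in V_a$. For $b\notin N[a]$ and $y\in V_b$, let $By$ be the $V_b$-component of $\phi(x,y)$.
For ordinary $c\notin N[a]$ write $Be_c=\lambda(c)e_c$. We compute $\phi(x,\cdot)$ on $Z$ in two ways.

First, let $b\notin N[a]$, let $c\notin N[a]$ be a good neighbor of $b$, and let $y\in V_b$ and $w=[e_c,y]$.
Apply \eqref{eqn:cocycle} modulo $Z$ to $(x,e_c,y)$. It shows that the component of $\phi(x,w)$ in $W_{b+c}$ is $[e_c,By+\lambda(c)y]$.
Now apply \eqref{eqn:cocycle} to $(x,e_c,w)$. Its last two terms vanish by Step 1, and $[\phi(e_c,w),x]\in I_a$ by Step 3.
Using Step 3 also for $\phi(x,w)$, we get
\begin{equation}\label{eqn:first}
 \phi(x,[e_c,[e_c,y]])_{b+2c}=[e_c,[e_c,By+2\lambda(c)y]].
\end{equation}

Second, let $\Omega$ be the set of ordinary vertices outside $N[a]$ on the side opposite to $a$, and let $p,q\in\Omega$ be distinct.
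Then $V_a$ commutes with $e_p$ and $e_q$. So \eqref{eqn:cocycle} and Step 2 give
\begin{equation}\label{eqn:second}
 \phi(x,[e_p,e_q])\equiv(\lambda(p)+\lambda(q))[e_p,e_q]\pmod{I_{\{a,p,q\}}}.
\end{equation}
If $p,q$ lie in different cells, then $[e_p,e_q]=\pm z_0$.
Taking the coefficient of $z_0$ shows that $\lambda(p)+\lambda(q)$ is the same for all such $p,q$.
Given $p,p'\in\Omega$, there is $q\in\Omega$ in a cell containing neither of them.
Therefore $\lambda$ has a constant value $\ell$ on $\Omega$.
Varying the pair in \eqref{eqn:second} by (P2), we obtain
\begin{equation}\label{eqn:scalar}
 \phi(x,z)\equiv 2\ell z\pmod{I_a}\qquad\text{for all $z\in Z$}.
\end{equation}

By \eqref{eqn:iso}, comparing \eqref{eqn:first} with \eqref{eqn:scalar} gives
\[ By=2(\ell-\lambda(c))\,y\qquad(y\in V_b). \]
If $b$ is on the same side as $a$, then $c\in\Omega$, so $B=0$ on $V_b$.
If $b\in\Omega$, then $c$ is on the same side as $a$, so $\lambda(c)=0$ and the formula reads $\ell=2\ell$.
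Hence $\ell=0$, all $\lambda(c)$ vanish, and $B=0$ on every $V_b$.
The first claim follows from Step 2 and skew-symmetry, and the second from \eqref{eqn:scalar}.

\medskip\noindent
\emph{Step 5. We may assume that $\phi(Z,\n)=0$.}

Let $p,q$ be a pair for a basis vector $z$, and let $x\in V_a$ with $a\notin N[\{p,q\}]$.
By Step 4, the equation $\delta\phi(e_p,e_q,x)=0$ gives
\begin{equation}\label{eqn:center}
 \phi(z,x)\equiv-[\phi^W(e_p,e_q),x]\pmod{I_{\{p,q\}}}.
\end{equation}
If $p',q'$ is another pair for $z$, Lemma \ref{lem:detect} now shows that
\[ \phi^W(e_p,e_q)-\phi^W(e_{p'},e_{q'})\in I_{\{p,q,p',q'\}}. \]
So we can define $w_z\in W$ by taking its $\eta$-component to be that of $\phi^W(e_p,e_q)$, for any pair for $z$ that avoids $\eta$.

Given any $x\in V_a$ and any path $\tau$, apply \eqref{eqn:center} to a pair that avoids $N[a]$ and $\tau$.
We see that $\phi(z,x)$ and $-[w_z,x]$ have the same $\tau$-component. Neither has a component in $Z_0$, so they are equal.
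Add $\partial f$, where $f(z)=w_z$. This achieves $\phi(Z,\n)=0$ and does not change $\phi^V$.

\medskip\noindent
\emph{Step 6. We may assume also that $\phi(W,V)\subseteq Z$, $\phi(V,V)\subseteq W\oplus Z$ and $\phi(W,W)=0$.}

Let $w\in W$, and let $x,y$ be generators at separated vertices. By Steps 4 and 5, the equation $\delta\phi(w,x,y)=0$ reduces to
\[ [\phi(w,x),y]+[x,\phi(w,y)]=0. \]
By Step 3 and Lemma \ref{lem:inner}, there is a linear map $f:W\to V$ with $\phi^W(w,x)=[fw,x]_0$ for all $x\in V$.
Subtract $\partial f$. Then $\phi(W,V)\subseteq Z$, we still have $\phi(Z,\n)=0$, and $\phi^V$ still vanishes on separated vertices.

Now \eqref{eqn:three} holds for all $x\in V_a$, $y\in V_b$ and all ordinary $c$.
For $c\notin N[b]$ its second term is zero and its third lies in $I_b$. So $\phi^V(x,y)\in V_b$ by Lemma \ref{lem:detect}.
By symmetry $\phi^V(x,y)\in V_a$, so it vanishes if $a\ne b$.
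If $a=b$, apply \eqref{eqn:three} with $c$ a good neighbor of $a$. Its last two terms vanish by the previous case, so $\phi^V(x,y)=0$ again.
Finally, $\delta\phi(x,y,w)=0$ now reduces to $\phi([x,y],w)=0$, which gives $\phi(W,W)=0$.

\medskip\noindent
\emph{Step 7. We may assume that $\phi\in P$.}

The coboundaries used in this step preserve the conclusions of Steps 5 and 6.
Let $h:\Lambda^2V\to W$ be the restriction of $\phi^W$.
For generators at three pairwise separated vertices we have $\cyc[h(x,y),u]=0$.
So for $x\in V_a$, Lemma \ref{lem:inner} applies to $h(x,\cdot)$ with $S=\{a\}$.
Letting $x$ run over a basis, we get $f\in\End(V)$ such that $h(x,y)\equiv[fx,y]_0$ modulo $I_a$
whenever $x\in V_a$, $y\in V_b$ and $a,b$ are separated. For such $x,y$, skew-symmetry gives
\[ h(x,y)-[fx,y]_0-[x,fy]_0\in W\cap I_a\cap I_b=0. \]
After subtracting $\partial f$, the map $h$ vanishes on separated vertices.

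Let $\rho=\sum x_i\wedge y_i$ have multidegree $a+b$ and satisfy $\sum[x_i,y_i]_0=0$.
For ordinary $c\notin N[\{a,b\}]$, the equation $\sum\delta\phi(x_i,y_i,e_c)=0$ reduces to $[h(\rho),e_c]=0$.
Hence $h(\rho)\in W_{a+b}$ by Lemma \ref{lem:detect}(b).
So the part of $h$ that does not preserve multidegrees vanishes on the kernel of $\mu_0:\Lambda^2V\to W$.
It therefore equals $f\circ\mu_0$ for some $f\in\End(W)$. After adding $\partial f$, the map $h$ preserves multidegrees.

Let $\beta$ be the part of $\phi:W\otimes V\to Z$ that does not preserve multidegrees, including its component in $Z_0$.
Since $\delta\phi\in O$, we have $\cyc\beta([x,y]_0,u)=0$ for all $x,y,u\in V$.
By the definition of $\cZ$, there is $f:\bigoplus_\tau Z_\tau\to Z$ with $\beta(w,x)=f[w,x]$.
Adding $\partial f$ removes $\beta$, and otherwise changes only the component $\Lambda^2V\to Z$ of $\phi$.
Now $\phi\in P$.
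\end{proof}

\section{The components}

\begin{proposition}\label{prop:smooth}
Let $\mu\in Y(k)$, with $\psi$ as in \S\ref{sec:psi}. The action map $GL_n\times Y\to\L_n$ is smooth at $(1,\mu)$.
\end{proposition}

\begin{proof}
We may take $k$ to be the residue field of the point, and use the infinitesimal lifting criterion \cite[Tag 02HX]{SP}.
Let $A$ be an Artin local ring with residue field $k$, and let $t\ne 0$ be an element annihilated by its maximal ideal.
Suppose that $\nu\in\L_n(A)$ reduces modulo $t$ to $\bar g\cdot\bar\mu$, where $(\bar g,\bar\mu)$ is a point of $GL_n\times Y$ lifting $(1,\mu)$.

Lift $\bar g$ to $g\in GL_n(A)$ and $\bar\mu$ to $\mu'\in P(A)$.
Then $g^{-1}\cdot\nu=\mu'+t\phi$ with $\phi$ defined over $k$, and
\[ 0=J(\mu'+t\phi)=J(\mu')+t\,\delta\phi. \]
Since $J(\mu')\in O(A)$ and $O$ is a direct summand of the module of alternating trilinear maps, we have $\delta\phi\in O$.
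By Proposition \ref{prop:main}, $\phi=\pi+\partial f$ with $\pi\in P$. Therefore
\[ (1+tf)g^{-1}\cdot\nu=\mu'+t\pi. \]
This is a Lie bracket in $P(A)$ that lifts $\mu$, so it belongs to $Y(A)$.
The point $(g(1-tf),\mu'+t\pi)$ lifts $(\bar g,\bar\mu)$ and maps to $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $Y^{\mathrm{sm}}\subseteq Y$ be the open set of those $\mu$ such that the action map is smooth at $(1,\mu)$.
It is stable under $H$, and the action map is smooth on $GL_n\times Y^{\mathrm{sm}}$.
By Proposition \ref{prop:smooth}, $Y^{\mathrm{sm}}$ meets every fiber of $Y\to\I$.

Order the summands of $\n$ by taking first the $V_a$, then the $W_\eta$, then $Z_0$, and then the $Z_\tau$.
Let $U_+$ be the unipotent block triangular group that maps each summand towards the later ones, and let $U_-$ be the opposite group.
Let $U'$ be the intersection of $U_+$ with $GL(V)\times GL(W)\times GL(Z_0)\times GL(\bigoplus_\tau Z_\tau)$.
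Then $\Sigma=U_-U'$ is an affine space, and by the Gauss decomposition the product map $\Sigma\times H\to GL_n$ is an open immersion.

Consider the action map $\iota:\Sigma\times Y^{\mathrm{sm}}\to\L_n$.
Its composite with the smooth surjection
\[ \Sigma\times H\times Y^{\mathrm{sm}}\to\Sigma\times Y^{\mathrm{sm}},\qquad(\sigma,h,\mu)\mapsto(\sigma,h\cdot\mu), \]
is smooth, so $\iota$ is smooth. By Proposition \ref{prop:isom}, $\iota$ is injective on points with values in local rings, so it is a monomorphism.
A smooth monomorphism is an open immersion \cite[17.9.1]{EGA}.

It remains to choose coordinates. Let $\R'\subseteq\R=PGL_3\times\I$ be the open set defined as follows.
The upper left entry of the matrix is invertible, and each module $V_o/K_i$ or $V_o/(K_i+K_j)$, say of rank $r$,
has the first $r$ basis vectors of $V_o$ as a basis.
Then $\R'$ is open in $\I\times\A^8$ and, by general position, it meets every fiber of $\R\to\I$.
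Over $\R'$ all the modules $\cW_\eta$ and $\cZ_\tau$ are free.
By \eqref{eqn:points}, the preimage $Y'\subseteq Y$ of $\R'$ is the product of $\R'$ with general linear groups and an affine space.

The fibers of $Y\to\I$ are irreducible, again by \eqref{eqn:points}. So $Y'\cap Y^{\mathrm{sm}}$ meets all of them, and
$U=\Sigma\times(Y'\cap Y^{\mathrm{sm}})$ is an open subscheme of some $\I\times\A^N$ that maps onto $\I$.
The restriction of $\iota$ to $U$ is the required open immersion.
The last assertion follows from Proposition \ref{prop:isom}, since $H$ preserves the fibers of $Y\to\I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $X_0$ be a model of $X$ over a number field, regarded as an integral scheme over $\Q$.
Then $X$ is a connected component of $X_0\otimes_\Q\C$. Choose $\I$ for $X_0$ by Lemma \ref{lem:staudt}.
By Theorem \ref{thm:2}, for all large $n$ a nonempty open subset of $X\times\C^N$ is isomorphic to an open subset of $\L_n(\C)$
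consisting of 3-step nilpotent algebras. The closure of this irreducible open set is a component of $\L_n(\C)$.
It is contained in the closed subset $\N_n(\C)$, so it is a component of $\N_n(\C)$ too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
(i) Lee and Vakil \cite[Theorem 1.3 and \S2.1]{LV} prove that for every point $y$ of a scheme $T$ of finite type over $\Z$
there is an incidence scheme with a smooth morphism to $T$ whose image contains $y$.
Compose this morphism with the smooth surjection $U\to\I$ of Theorem \ref{thm:2}.

(ii) By Theorem \ref{thm:1}, $\L_n(\C)$ has a nonempty open subset $\mathcal U$ consisting of nilpotent algebras.
Choose $\n\in\mathcal U$ whose orbit has the largest possible dimension.
If $\g$ degenerates to $\n$, then the orbit of $\g$ meets $\mathcal U$, so its dimension is at most that of the orbit of $\n$.
Orbits in the boundary of an orbit have smaller dimension. Hence $\g\simeq\n$.
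\end{proof}

\begin{example}
The following special cases hold for all sufficiently large $n$.
\begin{enumerate}
\item Taking for $X$ a curve of positive genus, we get components of $\N_n(\C)$ and of $\L_n(\C)$ that are not unirational.
\item Taking $T=\Spec\Z[\epsilon]/(\epsilon^2)$ and its generic point, we get components of $\L_n\otimes\C$
that consist of nilpotent algebras and are generically non reduced.
\item Taking $T=\Spec\mathbb F_p$, we get 3-step nilpotent Lie algebras over a finite field of characteristic $p$
that lift to no local ring in which $p\ne 0$.
\item Taking $X=\Spec\Q(\sqrt2)$ in Lemma \ref{lem:staudt}, we get an open subscheme of $\L_n\otimes\Q$
that consists of nilpotent algebras and has real points but no rational points.
None of these real Lie algebras has a rational form, because $GL_n(\Q)$ is dense in $GL_n(\mathbb R)$.
By Malcev's criterion, there is thus a nonempty open set of real brackets whose simply connected groups are nilpotent and have no lattice.
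\end{enumerate}
\end{example}

\end{document}
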